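# A dimension-free Berry–Esseen theorem for nonlinear statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T=W+D$ be an $\mathbb R^d$-valued statistic of independent observations, where $W$ is a standardized sum and $D$ is an arbitrary remainder. We bound the error of the normal approximation to $T$, over all convex sets, in terms of the Lyapunov ratio of $W$, the mean size of $D$ and the Efron–Stein norm of $D$. The constant is absolute. We deduce the sharp rate in the multivariate delta method, in both the sample size and the dimension. We also obtain a Berry–Esseen theorem with an absolute constant for self-normalized sums of random vectors.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent random elements. Consider an $\mathbb R^d$-valued statistic
$$T=W+D,\qquad W=\sum_i\xi_i,\qquad \xi_i=\xi_i(X_i),\qquad \mathbb E\xi_i=0,\qquad \sum_i\operatorname{Cov}\xi_i=I,$$
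where $D$ is any measurable function of $X_1,\dots,X_n$. Let $D^{(i)}$ be $D$ with $X_i$ replaced by an independent copy. Put
$$\gamma_p=\sum_i\mathbb E|\xi_i|^p,\qquad \delta=\min\{\gamma_3,\sqrt{\gamma_4}\},\qquad \eta=\Big(\sum_i\mathbb E|D-D^{(i)}|^2\Big)^{1/2}.$$
Throughout, $Z\sim N(0,I)$ is independent of everything else, and $a\lesssim b$ means $a\le Cb$ with an absolute constant $C$. The convex distance is
$$d_c(T,Z)=\sup_{A\text{ convex Borel}}|\mathbb P(T\in A)-\mathbb P(Z\in A)|.$$

### Previous results

For $d=1$, the general theory is due to van Zwet [14] and Chen and Shao [5]. Pinelis and Molzon [11] built on [5] to obtain the rate $n^{-1/2}$ for real-valued smooth functions of a vector mean. Bentkus and Götze [3] treated Student's statistic under third moments.

For $D=0$, Bentkus [2] proved $d_c(W,Z)\lesssim d^{1/4}\gamma_3$; see also Raič [12]. Fang and Koike [7] obtained $d^{1/4}\sqrt{\gamma_4}$ up to a logarithm. The factor $d^{1/4}$ was recently removed by Ling [9] for third moments, and by Zhilova [15] for third and fourth moments. Zhilova also gave matching lower bounds.

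For general $D$ and $d$, Shao and Zhang [13] proved
$$d_c(T,Z)\lesssim d^{1/2}\gamma_3+\mathbb E|W||D|+\sum_i\mathbb E|\xi_i||D-D^{(i)}|.$$
The best bounds I know are those of Cai, Yang and Zhang [4]. They proved
$$d_c(T,Z)\lesssim d^{1/4}\gamma_3+(1+\log d)\sum_i\|\xi_i\|_{L^3}\|D-D^{(i)}\|_{L^2}+\|D\|_{L^{3/2}},$$
and a fourth-moment version with leading term $d^{1/4}\sqrt{\gamma_4}$. For a symmetric statistic of i.i.d. observations, the middle term is at least $\sqrt d\,(1+\log d)\,\eta$.

### New results

We remove the dimension from both the linear and the nonlinear terms.

**Theorem 1.** For all $n$, $d$ and $T$ as above,
$$d_c(T,Z)\lesssim \delta+\mathbb E|D|+\eta .$$

For $D=0$ this contains the third- and fourth-moment bounds of [9, 15], apart from the values of the constants. The proof does not use those bounds.

If $T$ is centered and square integrable and $W$ is its Hájek projection, Hoeffding's decomposition bounds $\mathbb E|D|+\eta$ by a constant times
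$$\Big(\sum_{i<j}\mathbb E|T-T^{(i)}-T^{(j)}+T^{(ij)}|^2\Big)^{1/2}.$$
Theorem 1 thus gives a dimension-free vector form of van Zwet's theorem.

**Theorem 2 (delta method).** Let $V,V_1,\dots,V_n$ be i.i.d. centered vectors in a separable Hilbert space, with sample mean $\bar V$. Let $f$ be a Borel map into $\mathbb R^d$ with $f(0)=0$. Suppose that $f$ is differentiable on $\{|x|\le r\}$ and that $\|f'(x)-L\|\le M|x|$ there, where $L=f'(0)$. If $\operatorname{Cov}(LV)=I$, then
$$d_c\big(\sqrt n f(\bar V),Z\big)\lesssim\frac{\min\{\mathbb E|LV|^3,(\mathbb E|LV|^4)^{1/2}\}+M\,\mathbb E|V|^2}{\sqrt n}+\frac{\mathbb E|V|^2}{nr^2}.$$

If $\mathbb E|V|^2\lesssim d$, $\mathbb E|LV|^4\lesssim d^2$ and $M,r\asymp1$, the rate is $d/\sqrt n$. In this setting [13] gives $d^2/\sqrt n$, and [4] gives $d^{3/2}(1+\log d)/\sqrt n$.

The rate is sharp, even for Gaussian data. Take $V\sim N(0,I)$ and $f(x)=x+(\frac M2|x|^2,0,\dots,0)$. The half-space $\{x_1\le1\}$ gives an error of
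$$\mathbb P\big(1-M|Z|^2/(2\sqrt n)<Z_1\le1\big)\gtrsim\min\{1,Md/\sqrt n\}.$$
So $d^2=o(n)$ is exactly the condition for the delta method to hold over convex sets, uniformly in this class.

For $d=1$, Theorem 2 weakens the condition $\mathbb E|V|^3<\infty$ of [11] to $\mathbb E|V|^2+\mathbb E|LV|^3<\infty$. It asks slightly more smoothness of $f$.

**Theorem 3 (self-normalized sums).** With the statistic defined arbitrarily when the matrix is singular,
$$d_c\Big(\big(\textstyle\sum_i\xi_i\xi_i^{\mathsf T}\big)^{-1/2}W,\ Z\Big)\lesssim\delta .$$

This extends the third-moment bound of [3] to all dimensions and all convex sets, with one constant. Centered balls correspond to Hotelling's $T^2$; for Berry–Esseen bounds in that case see also [8].

We do not compute the constants, and we do not treat nonuniform bounds.

### Method

A convex set can have Gaussian perimeter of order $d^{1/4}$ [10]. We therefore cannot simply bound the probability that $W$ lies within $|D|$ of the boundary.

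We first work on the discrete cube. There we add Gaussian noise gradually and smooth $D$ at the same rate. Each increment of noise is traded for sign flips at nonnegative rates. Because the rates are nonnegative, convexity lets us discard the full Hessian of the test function and keep only a rank-one error. The remaining first-order errors are square-summable over scales, and an energy term absorbs them.

The passage from the cube to general observations follows Zhilova's random-swap argument [15]. Self-bounding recursions appear in [2, 12], and anisotropic smoothing in [9, 15]. The monotone vector fields of Step 1 come from the concentration-inequality approach [5, 13]. The cutoff in Step 3 is modeled on Lipschitz truncation of Sobolev maps, as in [1].

## 2. Preliminaries

We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, and $\|\cdot\|$ for the operator norm. The standard normal distribution function and density are $\Phi$ and $\varphi$. If $\sum_iv_iv_i^{\mathsf T}=I$, then for scalars $a_i$ and vectors $e_i$,
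$$\Big|\sum_ia_iv_i\Big|^2\le\sum_ia_i^2,\qquad\Big|\sum_ie_iv_i^{\mathsf T}\Big|^2\le\sum_i|e_i|^2 .$$
We use these two inequalities without comment.

**Calculus on the cube.** Let $\varepsilon$ be uniform on $\{\pm1\}^n$, and let $\varepsilon^i$ be $\varepsilon$ with its $i$th sign flipped. Set
$$\mathbb E_iF=\tfrac12\big(F(\varepsilon)+F(\varepsilon^i)\big),\qquad \partial_iF=\tfrac12\varepsilon_i\big(F(\varepsilon)-F(\varepsilon^i)\big).$$
Neither depends on $\varepsilon_i$. We have $F=\mathbb E_iF+\varepsilon_i\partial_iF$ and $\partial_i(FG)=\mathbb E_iF\,\partial_iG+\partial_iF\,\mathbb E_iG$. Write $\partial F=(\partial_iF)_i$ and $\|F\|_{1,2}^2=\mathbb E|F|^2+\mathbb E|\partial F|^2$.

For a scalar or vector family $(F_i)_{i\in\mathcal S}$, put
$$\operatorname{div}F=\sum_i\varepsilon_i\mathbb E_iF_i=\sum_i(\varepsilon_iF_i-\partial_iF_i).$$
Then
$$\sum_i\mathbb E\,F_i\cdot\partial_iG=\mathbb E\,G\cdot\operatorname{div}F,\qquad \mathbb E|\operatorname{div}F|^2\le\sum_{i\in\mathcal S}\mathbb E|F_i|^2+\sum_{i,j\in\mathcal S}\mathbb E|\partial_jF_i|^2. \tag{1}$$
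The inequality holds because, for $i\neq j$, the cross term equals $\mathbb E[\partial_j\mathbb E_iF_i\cdot\partial_i\mathbb E_jF_j]$.

**Gaussian geometry.** For $H\succ0$ let $|p|_H^2=p^{\mathsf T}Hp$, and let $\mathbb B$ be the unit ball. For a closed convex set $A\ne\emptyset,\mathbb R^d$, define
$$\varrho_A(x)=\max_{|p|_H=1}\Big(p\cdot x-\sup_{a\in A}p\cdot a\Big).$$
This function is convex, $A=\{\varrho_A\le0\}$, and $|\nabla\varrho_A|_H=1$ almost everywhere. Also $x+H^{1/2}\mathbb B\subset A$ whenever $\varrho_A(x)\le-1$. The next lemma is a form of Nazarov's perimeter bound [10].

**Lemma 4.** For $a\in\mathbb R$ and $s>0$, $\ \mathbb P(a\le\varrho_A(Z)\le a+s)\le2s|H|^{1/2}$.

*Proof.* Let $\ell=|H|^{-1/2}$. We may assume $s\le\ell$. Let $\psi$ rise linearly from $0$ to $1$ on $[a,a+s]$, fall linearly to $0$ on $[a+s,a+s+\ell]$, and vanish elsewhere. It has a primitive $\Psi$ with $|\Psi|\le\ell/2$. Gaussian integration by parts and convexity give, after mollification,
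$$\mathbb E\psi'(\varrho_A(Z))\le\mathbb E\big[\Psi(\varrho_A(Z))(Z^{\mathsf T}HZ-\operatorname{tr}H)\big]\le\ell|H|.$$
The left side is at least $s^{-1}\mathbb P(a\le\varrho_A(Z)\le a+s)-1/\ell$. ∎

**Lemma 5.** Let $u$ be concave and $C^1$, with $|\nabla u|_H\le\ell$ everywhere. For every random vector $Y$,
$$\mathbb E\frac{|\nabla u(Y)|_H^2}{1+u(Y)^2}\lesssim\ell^2d_c(Y,Z)+\ell|H|^{1/2}.$$

*Proof.* Rescaling $H$, assume $\ell=1$. The function $u_-(x)=\min_{y\in H^{1/2}\mathbb B}u(x+y)$ is concave, and $u_-\le u-|\nabla u|_H$. Hence
$$\frac{|\nabla u|_H^2}{1+u^2}\le3\int\mathbf 1\{u_-<s\le u\}\frac{ds}{1+s^2}.$$
Let $A=\{u\ge s\}$. The set $\{u_-<s\le u\}$ is a difference of nested convex sets, and it is empty or contained in $\{-1<\varrho_A\le0\}$. By Lemma 4, $Y$ lies in it with probability at most $2d_c(Y,Z)+2|H|^{1/2}$. ∎

Call $h=\Phi(u_0)$ an *$H$-test function* if $u_0$ is smooth and concave, its derivatives of each positive order are bounded, and $|\nabla u_0|_H\le1$.

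**Lemma 6.** Let $h$ be an $H$-test function and $R$ a symmetric matrix. Then $u(x)=\Phi^{-1}(\mathbb Eh(x+RZ))$ is concave, $|\nabla u|_H\le1$, and $|R\nabla u|\le1$.

*Proof.* Let $\nu$ be the standard Gaussian measure on $\mathbb R^{d+1}$. Then $u(x)=\Phi^{-1}(\nu(K_x))$, where $K_x=\{(z,s):s\le u_0(x+Rz)\}$. Ehrhard's inequality [6] states that $\Phi^{-1}\circ\nu$ is concave under Minkowski combinations of convex sets. Hence $u$ is concave.

By the Neyman–Pearson lemma, translating a set by $a$ changes $\Phi^{-1}\circ\nu$ by at most $|a|$. Now use $K_{x+H^{1/2}a}\subset K_x+(0,|a|)$ and $K_{x+Ra}=K_x-(a,0)$. ∎

## 3. The theorem on the cube

**Theorem 7.** Let $\sum_iv_iv_i^{\mathsf T}=I$, $W=\sum_i\varepsilon_iv_i$ and $D:\{\pm1\}^n\to\mathbb R^d$. If
$$\max_i|v_i|\le\tau/2,\qquad\sum_i|v_i|^4\le\tau^2,\qquad\|D\|_{1,2}\le\tau, \tag{2}$$
then $d_c(W+D,Z)\lesssim\tau$.

By conditioning on the signs with $v_i=0$ and using Jensen's inequality, we may assume that all $v_i\neq0$. Fix the $v_i$. Let $K<\infty$ be the supremum of $d_c(W+D,Z)/\tau$ over all pairs $(D,\tau)$ satisfying (2). We must show that $K\lesssim1$.

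Fix such a pair with $\tau\le1/100$, and a number $\lambda\ge1$. Implied constants will not depend on $K$ or $\lambda$. Put
$$Q=\sum_i|v_i|v_iv_i^{\mathsf T},\qquad H=\lambda^2\tau Q,$$
so that $|Q|\le\tau$ and $|H|^{1/2}\le\lambda\tau$. We shall prove that every $H$-test function $h$ satisfies
$$|\mathbb Eh(W+D)-\mathbb Eh(Z)|\lesssim\tau(1+K/\lambda). \tag{3}$$

**Why (3) suffices.** Let $\Delta=d_c(W+D,Z)$. By inner regularity it is enough to consider nonempty compact convex sets $A$. Put
$$\psi(s)=\mathbb P(\varrho_A(W+D)\le s)-\mathbb P(\varrho_A(Z)\le s),$$
so $|\psi|\le\Delta$. By mollification, (3) applies to $h=\Phi(\pm1-\varrho_A)$, and it bounds $|\mathbb E\psi(Z_1\pm1)|$. For $s\ge0$, Lemma 4 gives $\psi(s)\ge\psi(0)-2s\lambda\tau$ and $\psi(-s)\le\psi(0)+2s\lambda\tau$. Therefore
$$\Phi(1)|\psi(0)|\le\Phi(-1)\Delta+C\tau(\lambda+K/\lambda).$$
Take the supremum over $A$, and then over $(D,\tau)$. This gives $K\le100+C'(\lambda+K/\lambda)$ with an absolute $C'\ge1$. Choosing $\lambda=2C'$ proves the theorem.

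### Step 1. Comparison once noise of size $\tau$ is present

We show that if $\|F\|_{1,2}\le2\tau$ and $c=\sqrt{1-2\tau^2}$, then
$$|\mathbb Eh(cW+F+\sqrt2\tau Z)-\mathbb Eh(Z)|\lesssim\tau. \tag{4}$$

By Lemma 6, $k_t:=\mathbb Eh(\cdot+tZ)$ equals $\Phi(u)$ with $u$ concave and $|\nabla u|\le1/t$. Let $\bar\varphi(a)=\int_a^\infty|\varphi'|$, so that $\varphi\le\bar\varphi\le1$. The vector field $\Psi_t=-\bar\varphi(u)\nabla u$ has derivative $|\varphi'(u)|\nabla u\nabla u^{\mathsf T}-\bar\varphi(u)\nabla^2u$. Hence
$$|\Psi_t|\le1/t,\qquad\pm\nabla^2k_t\preceq\nabla\Psi_t. \tag{5}$$

*Removing $F$.* Take $k=k_t$ and $\Psi=\Psi_t$ with $t=\sqrt2\tau$. For $s\in[0,1]$ let $Y=cW+sF$, $x_i=\partial_iY$ and $b_i=v_i\cdot F/c$. Then $F=\sum_ib_ix_i-s\sum_ib_i\partial_iF$. Integrating (5) along the segment from $Y(\varepsilon)$ to $Y(\varepsilon^i)$ gives
$$|x_i\cdot\nabla k(Y)-\partial_i[k(Y)]|\le2x_i\cdot\partial_i[\Psi(Y)].$$
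By (1) and (2),
$$|\mathbb E\nabla k(Y)\cdot F|\le\mathbb E|\operatorname{div}b|+\frac2\tau\mathbb E\big|\operatorname{div}(|b_i|v_i)_i\big|+\frac3\tau\mathbb E\sum_i|b_i||\partial_iF|\lesssim\tau .$$
Integration over $s$ reduces (4) to the case $F=0$.

*The linear part.* For $\sqrt2\tau\le t<1$, let $a=\sqrt{1-t^2}$ and $p_i(s)=v_i^{\mathsf T}\nabla^2k_t(a\mathbb E_iW+sav_i)v_i$. Integration by parts in $Z$ and in $\varepsilon$ gives
$$\frac d{dt}\mathbb Ek_t(aW)=\frac t2\sum_i\mathbb E\Big[p_i(1)+p_i(-1)-\int_{-1}^1p_i\Big].$$
The bracket has absolute value at most $\frac12\int_{-1}^1|p_i''|$. Write $k_t=\mathbb Ek_{t/\sqrt2}(\cdot+tZ/\sqrt2)$, move two derivatives onto the density of $Z$, and apply (5). With $\alpha_i=|(v_i\cdot Z)^2-|v_i|^2|$, this yields
$$\Big|\frac d{dt}\mathbb Ek_t(aW)\Big|\lesssim\frac1t\sum_i\mathbb E\,\alpha_iv_i\cdot\partial_i\big[\Psi_{t/\sqrt2}(aW+tZ/\sqrt2)\big]\lesssim\frac1{t^2}\mathbb E\Big|\sum_i\varepsilon_i\alpha_iv_i\Big|\lesssim\frac{\tau^2}{t^2}.$$
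The last step uses $\sum_i|v_i|^6\le\tau^4$. Integration over $t$ proves (4).

### Step 2. A path that creates the noise

Fix $\varsigma\in\{\pm1\}$ and let $0\le t\le\tau$. Dots denote $t$-derivatives, which exist except at finitely many times. We often suppress the dependence on $t$.

Define the overlapping sets of short and long indices
$$\mathcal S=\{i:|v_i|<t\},\qquad \mathcal L=\{i:|v_i|\ge t/2\},$$
and put
$$\sigma_i=\min\{t,2(t-|v_i|)_+\},\qquad w_i=2\cdot\mathbf 1\{|v_i|<t\}-\mathbf 1\{|v_i|<t/2\},\qquad R=\sum_i\sigma_iv_iv_i^{\mathsf T}.$$
Then $\dot\sigma_i=w_i$, and $w_i=0$ off $\mathcal S$. Moreover $R_0=0$, $R_\tau=\tau I$, and
$$|w_i-1|\le\mathbf 1_{\mathcal L}(i),\qquad0\le t-\sigma_i\le\min\{t,|v_i|\}\mathbf 1_{\mathcal L}(i),\qquad 0\preceq R\preceq tI\preceq R+Q. \tag{6}$$

Smooth $D$ in the short coordinates by setting its Walsh coefficients, for $B\subset\{1,\dots,n\}$, to
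$$\widehat{D_t}(B)=\exp\Big(-\tfrac12\sum_{i\in B}(t^2-|v_i|^2)_+\Big)\widehat D(B).$$
Define
$$N_t^2=1+\sum_{i\in\mathcal L}|v_i|^2+\sum_B|B|\,|B\cap\mathcal S|\,|\widehat{D_t}(B)|^2.$$
The last sum equals $-\frac1{2t}\frac d{dt}\mathbb E|\partial D_t|^2$. Hence
$$\int_0^\tau tN_t^2\,dt\le3\tau^2,\qquad\mathbb E|\dot D_t|^2\le t^2N_t^2,\qquad\sum_{j\in\mathcal S}\mathbb E|\partial_j\partial D_t|^2\le N_t^2. \tag{7}$$

With $a_i=\mathbb E|v_i\cdot Z|$ and $c=\sqrt{1-2t^2}$, the path is
$$Y_t=cW+D_t+U_t+RZ,\qquad U_t=2\varsigma\sum_i\sigma_ia_i\varepsilon_iv_i .$$
Thus $Y_0=W+D$ and $\|(D_t+U_t)/c\|_{1,2}\le2\tau$. Write
$$e_i=\partial_i(D_t+U_t),\qquad e=(e_i)_i,\qquad x_i=\partial_iY_t=cv_i+e_i.$$

The test function also evolves:
$$h_t=\mathbb Eh(\cdot+RZ),\qquad u=\Phi^{-1}(h_t)-\varsigma\tau,\qquad g=\Phi(u),\qquad G=g(Y_t).$$
Note that $|g-h_t|\le\tau$. By Lemma 6, $u$ is concave. By (6), $t|p|\le|Rp|+|Qp|$ for all $p$, and $Q^2\preceq H$. So Lemma 6 also gives
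$$|\nabla u|_H\le1,\qquad|\nabla u|\le2/t. \tag{8}$$

From now on $u$, $\nabla u$ and $\nabla g$ are evaluated at $Y_t$, and $\mathbb E_Z$ averages over $Z$ only. The identity $\dot h_t=\operatorname{tr}(R\dot R\nabla^2h_t)$ and the chain rule give
$$\dot g=\operatorname{tr}(R\dot R\nabla^2g)-\varsigma\tau\varphi(u)\,R\nabla u\cdot\dot R\nabla u .$$
The derivatives of $g$ grow at most exponentially, so we may integrate by parts in $Z$:
$$\varsigma\frac d{dt}\mathbb E_ZG=\varsigma\,\mathbb E_Z\nabla g\cdot\Big(2\dot RZ+\dot U+\dot D_t-\frac{2t}cW\Big)-\tau\,\mathbb E_Z\varphi(u)\,R\nabla u\cdot\dot R\nabla u. \tag{9}$$

By (6), both $|Rp/t-p|^2$ and $|\dot Rp-p|^2$ are at most $\sum_{i\in\mathcal L}(v_i\cdot p)^2\le2|p|_Q^2/t$. Consequently
$$Rp\cdot\dot Rp\ge\tfrac t2|p|^2-6|p|_Q^2. \tag{10}$$

### Step 3. A cutoff and the flip velocities

Write $\|F\|_Z=(\mathbb E_Z|F|^2)^{1/2}$, a function of $\varepsilon$. Define
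$$\zeta_t=\sum_iw_i\varepsilon_i(|v_i\cdot Z|-a_i)v_i,\qquad m_t=\sup_{t\le s\le\tau}|\partial D_s|+\sup_{0\le s\le\tau}\|\zeta_s\|_Z,$$
$$\rho_j=\sup_{t\le s\le\tau}|\partial_j\partial D_s|+2|v_j|^2,\qquad\rho^2=\sum_{j\in\mathcal S}\rho_j^2 .$$
Each of $|\partial_jm_t|$, $|\partial_je|$ and $\|\partial_j\zeta_t\|_Z$ is at most $\rho_j$. We claim that
$$\mathbb Em_0^2\lesssim\tau^2,\qquad\mathbb E\rho^2\lesssim N_t^2. \tag{11}$$

For $s\ge t$ we have $D_s=P_sD_t$, where $P_s$ multiplies the $B$th Walsh coefficient by $\prod_{i\in B}p_i(s)$, and the $p_i(s)\in(0,1]$ are nonincreasing in $s$. Thus $P_sF$ is the average of $\mathbb E[F\mid\varepsilon_i:\vartheta_i\le p_i(s)]$ over independent uniform $\vartheta_i\in[0,1]$. For fixed $\vartheta$ this is a reverse martingale in $s$. Doob's inequality therefore gives $\mathbb E\sup_s|P_sF|^2\le4\mathbb E|F|^2$.

Since $\partial_iP_s=p_i(s)P_s\partial_i$, this and (7) bound the terms involving $D_s$. Finally, $\zeta_s$ is a combination of two partial sums of a Hilbert-space Rademacher series, ordered by $|v_i|$, whose terms have norms at most $|v_i|^2$. Doob's inequality applies again, and (11) follows.

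Introduce the cutoffs
$$\chi=(1-20m_t)_+,\qquad\theta=\min\{1,(2-20m_t)_+\}.$$
The function $\chi$ is nondecreasing in $t$, and $\theta=1$ where $\chi>0$. Where $\theta>0$, we have $|e|\le\frac1{10}+2\tau^2$ and $\|\zeta\|_Z\le\frac1{10}$.

Let primes denote values at $\varepsilon^j$. Apply $\theta e-\theta'e'=(\theta-\theta')e+\theta'(e-e')$ at the endpoint where $\theta$ is larger, and argue likewise for $\zeta$. This gives
$$|\partial_j\chi|+|\partial_j\theta|+|\partial_j(\theta e)|+\|\partial_j(\theta\zeta)\|_Z\lesssim\rho_j. \tag{12}$$

Now define
$$J=\frac\theta c\sum_iw_ie_iv_i^{\mathsf T},\qquad y=(I+J)^{-1}(Z-\varsigma\theta\zeta),\qquad q=y-Z,\qquad b_i=\frac2cw_i\,v_i\cdot y .$$
Here $|J|\le1/4$, $\mathbb E_Zy=0$, and $b_i=0$ off $\mathcal S$.

From $q=-(I+J)^{-1}(JZ+\varsigma\theta\zeta)$ we get $\|q\|_Z\le1$. Hence $\|By\|_Z\le2|B|$ for every matrix or row vector $B$ not depending on $Z$. Also
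$$(I+J)(y-y')=(J'-J)y'-\varsigma(\theta\zeta-\theta'\zeta').$$
With (12), these facts give
$$\|\partial_jq\|_Z\lesssim\rho_j,\qquad\|b_i\|_Z\lesssim|v_i|,\qquad\|\partial_jb_i\|_Z\lesssim|v_i|\rho_j. \tag{13}$$

We also need bounds for each index that are uniform in $t$. Put
$$\mu_i=\mathbb E|\partial_iD|^2+|v_i|^4+\sum_j\big[\mathbb E(v_i\cdot\partial_jD)^2+|v_j|^2(v_i\cdot v_j)^2\big],$$
so that $\sum_i\mu_i\le4\tau^2$. Since $q=-Jy-\varsigma\theta\zeta$ and $|J^{\mathsf T}v_i|^2\lesssim\sum_j(v_i\cdot e_j)^2$,
$$\mathbb E|e_i|^2+\mathbb E(v_i\cdot q)^2\lesssim\mu_i. \tag{14}$$

The definitions of $U$ and $y$ were chosen for the following identity. Where $\chi>0$,
$$\sum_ib_ix_i=2(\dot R+J)y=2\dot RZ-2\varsigma\zeta+2(\dot R-I)q,\qquad\sum_i\varepsilon_i|b_i|x_i=2\zeta+\varsigma\dot U+\Xi,$$
with
$$\Xi=\sum_i\varepsilon_iF_i,\qquad F_i=\alpha_iv_i+|b_i|\theta e_i,\qquad\alpha_i=2w_i(|v_i\cdot y|-|v_i\cdot Z|).$$
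Thus $\zeta$ cancels, and where $\chi>0$,
$$\varsigma(2\dot RZ+\dot U)=\sum_i(\varsigma b_i+\varepsilon_i|b_i|)x_i-2\varsigma(\dot R-I)q-\Xi. \tag{15}$$

### Step 4. The differential inequality

For all real $a$ and $s$,
$$|\Phi(a+s)-\Phi(a)|^2+|\Phi(a+s)-\Phi(a)-s\varphi(a)|\lesssim\frac{s^2}{1+a^2}.$$
This follows from Taylor's formula if $|s|\le(1+|a|)/2$, and is immediate otherwise.

Concavity of $u$ gives $G(\varepsilon^i)\le\Phi(u-2\varepsilon_ix_i\cdot\nabla u)$. Put $r_i=(x_i\cdot\nabla u)^2/(1+u^2)$. It follows that
$$\varepsilon_ix_i\cdot\nabla g\le\varepsilon_i\partial_iG+Cr_i,\qquad\mathbb E(\partial_iG)^2=\tfrac12\mathbb E(G(\varepsilon^i)-G)_+^2\lesssim\mathbb Er_i. \tag{16}$$
By (8),
$$r_i\lesssim\frac{(v_i\cdot\nabla u)^2}{1+u^2}+\frac{|e_i|^2}{t^2}. \tag{17}$$

Let $Q_Z=\sum_i(|v_i|+|v_i\cdot Z|)v_iv_i^{\mathsf T}$, and define
$$\mathcal E_t=\mathbb E\chi^2|\nabla g|^2,\qquad\mathcal R_t=\mathbb E\frac{|\nabla u|_{Q_Z}^2}{1+u^2},\qquad\mathcal M_t=\sum_i\mu_i\min\Big\{\frac1{|v_i|},\frac{|v_i|}{t^2}\Big\}.$$
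Note that $\int_0^\infty\mathcal M_t\,dt\le8\tau^2$.

Put $\beta_i=\chi^2b_i$. Multiply the first inequality in (16) by the nonnegative rate $|\beta_i|+\varsigma\varepsilon_i\beta_i$, sum over $i$, and take expectations. Using (1), (9), (10) and (15), we obtain
$$\varsigma\,\mathbb E\Big[\chi^2\frac d{dt}\mathbb E_ZG\Big]\le-\frac{\tau t}2\mathcal E_t+C\Big(\mathcal R_t+\sum_{k=1}^5|\mathcal T_k|\Big), \tag{18}$$
where
$$\mathcal T_1=\mathbb E\,G\operatorname{div}\beta+\mathbb E\chi^2\nabla g\cdot\Big(\dot D_t-\frac{2t}cW\Big),\qquad\mathcal T_2=\sum_i\mathbb E\,\partial_i|\beta_i|\,\partial_iG,$$
$$\mathcal T_3=\sum_i\mathbb E|\beta_i|r_i,\qquad\mathcal T_4=\mathbb E\chi^2\nabla g\cdot(\dot R-I)q,\qquad\mathcal T_5=\mathbb E\chi^2\nabla g\cdot\Xi .$$

### Step 5. The five errors

We show that
$$\sum_k|\mathcal T_k|\lesssim tN_t\sqrt{\mathcal E_t}+tN_t^2+\mathcal R_t+\mathcal M_t. \tag{19}$$

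**The term $\mathcal T_1$.** Use the identities
$$\operatorname{div}\beta=\chi^2\operatorname{div}b-\sum_i\partial_i(\chi^2)\,b_i(\varepsilon^i),\qquad \partial_i(\chi^2)=2\chi\partial_i\chi-2\varepsilon_i(\partial_i\chi)^2.$$
With $\widetilde W=\sum_iw_i\varepsilon_iv_i$, they give $\operatorname{div}\beta=\frac2c\chi^2Z\cdot\widetilde W+\chi\Theta_1+\Theta_2$, where
$$\Theta_1=\frac2c\chi\operatorname{div}(w_iv_i\cdot q)_i-2\sum_ib_i\partial_i\chi,\qquad\Theta_2=\sum_i\varepsilon_i\big[4\chi\,\partial_i\chi\,\partial_ib_i+2(\partial_i\chi)^2b_i(\varepsilon^i)\big].$$
The sum $\sum_ib_i\partial_i\chi$ has the form $p\cdot y$, where $p$ does not depend on $Z$ and $|p|\lesssim\rho$. So (1) and (11)–(13) give $\mathbb E\Theta_1^2\lesssim N_t^2$ and $\mathbb E|\Theta_2|\lesssim tN_t^2$.

Since $\mathbb E_Z\Theta_1=0$, the Gaussian Poincaré inequality gives $|\mathbb E_ZG\Theta_1|\le t\|\nabla g\|_Z\|\Theta_1\|_Z$.

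Finally, $\mathbb E_Z[G\,Z\cdot\widetilde W]=\mathbb E_Z\nabla g\cdot R\widetilde W$, and by (6),
$$\mathbb E|R\widetilde W-tW|^2=\sum_i|w_i(R-tI)v_i+t(w_i-1)v_i|^2\lesssim t^2\sum_{i\in\mathcal L}|v_i|^2 .$$
With (7) and Cauchy–Schwarz, we get $|\mathcal T_1|\lesssim tN_t\sqrt{\mathcal E_t}+tN_t^2$.

**The term $\mathcal T_2$.** By (12) and (13), $\|\partial_i\beta_i\|_Z\lesssim|v_i|\rho_i$. Hence, by (11), (14), (16) and (17),
$$|\mathcal T_2|\le\sum_{i\in\mathcal S}\Big[|v_i|\,\mathbb E(\partial_iG)^2+\frac{\mathbb E(\partial_i\beta_i)^2}{|v_i|}\Big]\lesssim\mathcal R_t+\mathcal M_t+tN_t^2 .$$

**The term $\mathcal T_3$.** For the first part of (17), use (8) and $|b_i|\lesssim|v_i\cdot Z|+|v_i|+(v_i\cdot q)^2/|v_i|$. For the second part, use $\mathbb E_Z|b_i|\lesssim|v_i|$. By (14),
$$\mathcal T_3\lesssim\mathcal R_t+\sum_{i\in\mathcal S}\frac{|v_i|}{t^2}\mathbb E\big[(v_i\cdot q)^2+|e_i|^2\big]\lesssim\mathcal R_t+\mathcal M_t .$$

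**The term $\mathcal T_4$.** By (6) and (14),
$$|\mathcal T_4|\le\sum_{i\in\mathcal L}\mathbb E\Big[|v_i|(v_i\cdot\nabla g)^2+\frac{(v_i\cdot q)^2}{|v_i|}\Big]\lesssim\mathcal R_t+\mathcal M_t .$$

**The term $\mathcal T_5$.** Write $\Xi=\operatorname{div}F+\sum_i\partial_iF_i$. Only indices with $|v_i|<t$ occur. We have $|\alpha_i|\le4|v_i\cdot q|$ and $|\partial_j\alpha_i|\le4|v_i\cdot\partial_jq|$. The product rule, (12) and (13) then give
$$\sum_i\|F_i\|_Z^2\lesssim t^2,\qquad\sum_i\|\partial_jF_i\|_Z^2\lesssim t^2\rho_j^2 .$$
So $\mathbb E|\operatorname{div}F|^2\lesssim t^2N_t^2$, by (1) and (11).

Since $e_i$ does not depend on $\varepsilon_i$, we have $\partial_iF_i=(\partial_i\alpha_i)v_i+\partial_i(\theta|b_i|)e_i$. Both scalar coefficients have $\|\cdot\|_Z$-norm $\lesssim t\rho_i$. Where $\chi>0$ we have $|e|\le1$, and so $\|\sum_i\partial_iF_i\|_Z\lesssim t\rho$ there. Therefore $|\mathcal T_5|\lesssim tN_t\sqrt{\mathcal E_t}$. This proves (19).

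### Step 6. The rank-one term and the conclusion

Let $\Lambda=\lambda\sqrt{\tau/t}\ge1$ and $\Upsilon=\big|\sum_i(|v_i\cdot Z|-\Lambda|v_i|)_+v_iv_i^{\mathsf T}\big|$. Then
$$Q_Z\preceq(1+\Lambda)Q+\Upsilon I,\qquad \mathbb E\Upsilon^2\le\tau^2\,\mathbb E(|Z_1|-\Lambda)_+^2\lesssim\tau^2\Lambda^{-6}.$$
By (8), at every point of $\mathbb R^d$,
$$|\nabla u|_{Q_Z}^2\le\ell^2:=\frac{1+\Lambda}{\lambda^2\tau}+\frac{4\Upsilon}{t^2},\qquad\text{and}\qquad\mathbb E\ell^2\lesssim\frac1{\lambda\sqrt{\tau t}}.$$

By the definition of $K$, the vector $W+(D_t+U_t)/c$ is within convex distance $2K\tau$ of the standard normal law. Conditionally on $Z$, apply Lemma 5 to this vector, the matrix $Q_Z$ and the function $x\mapsto u(cx+RZ)$. Since $\mathbb E|Q_Z|\le2\tau$,
$$\mathcal R_t\lesssim K\tau\,\mathbb E\ell^2+(\tau\,\mathbb E\ell^2)^{1/2}\lesssim(1+K/\lambda)\sqrt{\tau/t}. \tag{20}$$

In (18), the negative term absorbs $CtN_t\sqrt{\mathcal E_t}$ at the cost of a constant times $tN_t^2/\tau$. Hence (7), (19) and (20) give
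$$\varsigma\int_0^\tau\mathbb E\Big[\chi^2\frac d{dt}\mathbb E_ZG\Big]dt\le C\int_0^\tau\Big(\frac{tN_t^2}\tau+\mathcal R_t+\mathcal M_t\Big)dt\lesssim\tau(1+K/\lambda).$$

For fixed $\varepsilon$, the function $1-\chi^2$ is nonnegative and nonincreasing in $t$, and $0\le\mathbb E_ZG\le1$. By the second mean value theorem, deleting $\chi^2$ changes the left side by at most $\mathbb E(1-\chi_0^2)\le40\,\mathbb Em_0\lesssim\tau$. Since $|g-h_t|\le\tau$, we conclude that
$$\varsigma\Big[\mathbb Eh\big(\sqrt{1-2\tau^2}\,W+D_\tau+U_\tau+\sqrt2\tau Z\big)-\mathbb Eh(W+D)\Big]\le C\tau(1+K/\lambda).$$
By (4), the first expectation is $\mathbb Eh(Z)+O(\tau)$. The two choices of $\varsigma$ give (3). Theorem 7 is proved. ∎

## 4. Proofs of Theorems 1 and 2

We may assume $\delta\le1/8$. Take independent copies $X_i^+,X_i^-$ of each observation, and independent signs $\varepsilon_i$. Realize $X_i$ as $X_i^{\varepsilon_i}$. Flipping $\varepsilon_i$ then replaces $X_i$ by an independent copy. Put
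$$\xi_i^\pm=\xi_i(X_i^\pm),\qquad s_i=\max\{|\xi_i^+|,|\xi_i^-|\},\qquad\mathcal I=\{i:s_i\le8\delta\},\qquad\kappa^2=\sum_{i\in\mathcal I}s_i^4.$$
Since $\sum_i\mathbb Es_i^p\le2\gamma_p$, either choice in the definition of $\delta$ gives
$$\mathbb E\sum_{i\notin\mathcal I}s_i^2\le\tfrac14,\qquad\mathbb E\kappa^2\le16\delta^2 .$$

Let $\mathcal F$ be generated by all the $X_i^\pm$ and by the signs outside $\mathcal I$. Define
$$v_i=\tfrac12(\xi_i^+-\xi_i^-)\mathbf 1_{\mathcal I}(i),\qquad\xi_i^0=\xi_i-\varepsilon_iv_i=\mathbb E[\xi_i\mid\mathcal F],\qquad W_0=\sum_i\xi_i^0.$$
Let $\Sigma=\sum_iv_iv_i^{\mathsf T}$ and $\bar\Sigma=\mathbb E\Sigma$. Then $\frac14I\preceq\bar\Sigma\preceq\frac12I$ and $\mathbb E|\Sigma-\bar\Sigma|^2\le16\delta^2$. The $\xi_i^0$ are independent and centered, with $\operatorname{Cov}W_0=I-\bar\Sigma$ and $\mathbb E|\xi_i^0|^p\le\mathbb E|\xi_i|^p$.

Fix a convex Borel set $A$. For $\Gamma\succeq I/16$, let $k_\Gamma(x)=\mathbb P(x+\Gamma^{1/2}Z\in A)$, and write $k=k_{\bar\Sigma}$. Bessel's inequality for Hermite polynomials and the heat equation give
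$$|\nabla^jk_\Gamma|\lesssim1\quad(j\le4),\qquad\partial k_\Gamma/\partial\Gamma=\tfrac12\nabla^2k_\Gamma. \tag{21}$$

For an $\mathbb R^d$-valued function $F$ of $(X^+,X^-,\varepsilon)$, put $\|F\|_{\mathcal F}^2=\mathbb E[|F|^2\mid\mathcal F]$ and
$$\mathsf N(F)=\mathbb E[|F|\mid\mathcal F]+\Big(\sum_{i\in\mathcal I}\|\partial_iF\|_{\mathcal F}^2\Big)^{1/2}.$$

**Lemma 8.** For every invertible $\mathcal F$-measurable matrix $\Omega$,
$$\big|\mathbb P(\Omega(W+F)\in A)-\mathbb P(\Omega(W_0+\bar\Sigma^{1/2}Z)\in A)\big|\lesssim\delta+\mathbb E\,\mathsf N(F).$$
Moreover, $|\mathbb P(W_0+\bar\Sigma^{1/2}Z\in A)-\mathbb P(Z\in A)|\lesssim\delta$.

*Proof.* Condition on $\mathcal F$. The Poincaré inequality on the cube gives $\|F\|_{\mathcal F}\le\mathsf N(F)$. If $|\Sigma-\bar\Sigma|\le1/8$, apply Theorem 7 to the vectors $\Sigma^{-1/2}v_i$, $i\in\mathcal I$, and the remainder $\Sigma^{-1/2}F$. Then replace $\Sigma$ by $\bar\Sigma$ using (21). The conditional error is
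$$\lesssim\delta+\kappa+\mathsf N(F)+|\Sigma-\bar\Sigma|.$$
This bound is trivial if $|\Sigma-\bar\Sigma|>1/8$. Taking expectations proves the first claim.

For the second, let $Y_s=\sqrt s\,W_0+\sqrt{1-s}\,(I-\bar\Sigma)^{1/2}Z$. Then
$$\frac d{ds}\mathbb Ek(Y_s)=\frac12\sum_i\mathbb E\Big[s^{-1/2}\xi_i^0\cdot\nabla k(Y_s)-\langle\operatorname{Cov}\xi_i^0,\nabla^2k(Y_s)\rangle\Big].$$
Expand the $i$th term around $Y_s-\sqrt s\,\xi_i^0$. The terms of first and second order cancel, so the derivative is $O(\gamma_3)$. Expanding one order further, and moving the third derivative back to $Y_s$, shows that it also equals
$$\frac{\sqrt s}4\sum_i\mathbb E\langle B,(\xi_i^0)^{\otimes3}\rangle+O(\gamma_4),\qquad B=\mathbb E\nabla^3k(Y_s).$$
By Cauchy–Schwarz, the sum has absolute value at most
$$\sqrt{\gamma_4}\,\Big(\sum_i\mathbb E|B(\xi_i^0,\cdot,\cdot)|^2\Big)^{1/2}\le\sqrt{\gamma_4}\,|B|\lesssim\sqrt{\gamma_4}.$$
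Integration over $s$ completes the proof. ∎

With $\Omega=I$, Lemma 8 gives
$$d_c(W+D,Z)\lesssim\delta+\mathbb E\,\mathsf N(D). \tag{22}$$

**Proof of Theorem 1.** Jensen's inequality gives $\mathbb E\,\mathsf N(D)\le\mathbb E|D|+\eta/2$. ∎

**Proof of Theorem 2.** Let $\pi$ be the nearest-point projection onto $\{|x|\le r\}$, and let $f_0=(f-L)\circ\pi$. Then
$$|f_0(x)-f_0(y)|\le\tfrac M2(|x|+|y|)|x-y|\quad\text{for all }x,y.$$
Take $\xi_i=LV_i/\sqrt n$ and $D=\sqrt nf_0(\bar V)$. Then $\sqrt nf(\bar V)=W+D$ outside an event of probability at most $\mathbb E|V|^2/(nr^2)$.

We have $\mathbb E|D|\le M\,\mathbb E|V|^2/\sqrt n$. For $i\in\mathcal I$,
$$\|\partial_iD\|_{\mathcal F}\le Mn^{-1/2}|V_i^+-V_i^-|\,\|\bar V\|_{\mathcal F}.$$
Cauchy–Schwarz gives $\mathbb E\,\mathsf N(D)\lesssim M\,\mathbb E|V|^2/\sqrt n$. Apply (22). ∎

## 5. Proof of Theorem 3

We keep the notation of Section 4. Put
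$$\bar\xi_i=\xi_i\mathbf 1\{|\xi_i|\le1\},\qquad S=\sum_i\bar\xi_i\bar\xi_i^{\mathsf T},\qquad A_i=\bar\xi_i\bar\xi_i^{\mathsf T}-\mathbb E\bar\xi_i\bar\xi_i^{\mathsf T}.$$
Let $\beta=\sum_i\mathbb E\min\{|\xi_i|^2,|\xi_i|^4\}$. Then $\beta\le\min\{\gamma_3,\gamma_4\}\le\delta$, $|\mathbb ES-I|\le\beta$, and $\mathbb E|S-I|^2\le2\beta$. No truncation occurs on $\mathcal I$, so
$$S_0:=\mathbb E[S\mid\mathcal F]=S-\sum_i\varepsilon_iB_i,\qquad B_i=\tfrac12\big(\xi_i^+(\xi_i^+)^{\mathsf T}-\xi_i^-(\xi_i^-)^{\mathsf T}\big)\mathbf 1_{\mathcal I}(i).$$
Note that $\sum_i|B_i|^2\le\kappa^2$.

**Moment bounds.** We claim that
$$\mathbb E|(S-I)W|^2\lesssim\beta,\qquad\mathbb E|(S-S_0)W|^2+\sum_i\mathbb E|B_iW|^2\lesssim\delta^2. \tag{23}$$
Let $C_i$ be centered random matrices such that the pairs $(C_i,\xi_i)$ are independent. Separating the diagonal terms gives
$$\mathbb E\Big|\sum_iC_iW\Big|^2\lesssim\sum_i\mathbb E\big(|C_i|^2+|C_i\xi_i|^2\big)+\Big|\sum_i\mathbb EC_i\xi_i\Big|^2 .$$
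The first sum is $O(\beta)$ for $C_i=A_i$, and $O(\delta^2)$ for $C_i=\varepsilon_iB_i$.

For the last term, let $x$ be a unit vector. Use $\mathbb E\,x\cdot A_i\xi_i=\mathbb E|\bar\xi_i|^2\,x\cdot\bar\xi_i$ in the first case, and
$$|x\cdot B_i\xi_i|\le s_i^2\mathbf 1_{\mathcal I}(i)\big(|x\cdot\xi_i^+|+|x\cdot\xi_i^-|\big)$$
in the second. Since $\sum_i\mathbb E(x\cdot\xi_i)^2=1$, Cauchy–Schwarz gives the same two orders.

Finally, $\mathbb E|(\mathbb ES-I)W|^2\le\beta^2$ and $\mathbb E|B_iW|^2\le4\mathbb E|B_i|^2$. This proves (23).

**Conditional linearization.** Fix a smooth function $\omega:\mathbb R\to[\frac12,2]$ such that $\omega(x)=x^{-1/2}$ on $[\frac12,2]$ and $\omega-1$ has compact support. The self-normalized sum equals $\omega(S)W$ outside an event of probability $O(\beta)$.

For symmetric matrices $S,S'$ and a vector $x$,
$$|\omega(S)-\omega(S')|\lesssim|S-S'|,\qquad|(\omega(S)-\omega(S'))x|\lesssim|(S-S')x|+|S-S'|\,|(S-I)x|. \tag{24}$$
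These follow from Fourier inversion of $\omega-1$ and the formulas
$$e^{isS}-e^{isS'}=i\int_0^se^{i(s-t)S'}(S-S')e^{itS}\,dt,\qquad|e^{itS}x-e^{it}x|\le|t|\,|(S-I)x| .$$

Let $\Omega=\omega(S_0)$ and $F_0=(\omega(S)-\Omega)W$, so that $\omega(S)W=\Omega(W+\Omega^{-1}F_0)$. By (23) and (24), $\mathbb E|F_0|\lesssim\delta$.

For $i\in\mathcal I$, let primes denote a flip of $\varepsilon_i$. Then
$$F_0-F_0'=(\omega(S)-\omega(S'))W+2\varepsilon_i(\omega(S')-\Omega)v_i .$$
Given $\mathcal F$, the matrices $S'$ and $S$ have the same law. So (24) gives
$$\Big(\sum_{i\in\mathcal I}\|\partial_iF_0\|_{\mathcal F}^2\Big)^{1/2}\lesssim\Big(\sum_i\|B_iW\|_{\mathcal F}^2\Big)^{1/2}+\kappa\|(S-I)W\|_{\mathcal F}+\kappa\|\Sigma\|^{1/2}.$$
The right side has expectation $O(\delta)$. By Lemma 8, it remains only to compare $\Omega(W_0+\bar\Sigma^{1/2}Z)$ with $W_0+\bar\Sigma^{1/2}Z$.

**Removing $\Omega$.** Put $B=S_0-I$. Since $BW_0=\mathbb E[BW\mid\mathcal F]$, (23) gives
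$$\mathbb E|B|^2+\mathbb E|BW_0|^2\lesssim\beta+\delta^2. \tag{25}$$
By the spectral theorem,
$$|(\Omega-I)x|\lesssim|Bx|,\qquad|(\Omega-I+B/2)x|\lesssim|B|\,|Bx|\quad\text{for all }x.$$

Let $\Omega_s=I+s(\Omega-I)$, and expand $s\mapsto k_{\Omega_s\bar\Sigma\Omega_s}(\Omega_sW_0)$ to first order at $s=0$. By (21), its second derivative on $[0,1]$ is $O(|B|^2+|BW_0|^2)$. So the two probabilities differ by $-\frac12\mathbb E\,\Pi(W_0;B)+O(\delta)$, where
$$\Pi(x;B)=\nabla k(x)\cdot Bx+\operatorname{tr}\big(\nabla^2k(x)B\bar\Sigma\big).$$

If $\delta=\sqrt{\gamma_4}$, then $\beta\le\delta^2$, and (25) gives $\mathbb E|\Pi(W_0;B)|\lesssim\delta$.

If $\delta=\gamma_3$, write $B=(\mathbb ES-I)+\sum_iA_i^0$, where $A_i^0=\mathbb E[A_i\mid\mathcal F]$. The first part contributes $O(\beta)$. The pair $(A_i^0,\xi_i^0)$ is centered and independent of $W_0-\xi_i^0$, so $\mathbb E\,\Pi(W_0-\xi_i^0;A_i^0)=0$. By (21) and the inequalities of Hölder and Jensen,
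$$|\mathbb E\,\Pi(W_0;A_i^0)|\lesssim\mathbb E|\xi_i^0|\big(|A_i^0|+|A_i^0(W_0-\xi_i^0)|\big)\le2\,\mathbb E|\xi_i^0||A_i^0|\lesssim\mathbb E|\xi_i|^3 .$$
Summing over $i$ completes the proof. ∎
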